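\documentclass[10pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\h}{\mathbb{H}}
\newcommand{\Nb}{\mathcal{N}}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\BS}{BS}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Hyperbolic planes in Sol are quasivertical}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A subset of the three-dimensional geometry $\Sol$ is \textit{quasivertical} if it is at finite Hausdorff distance from a union of vertical geodesics. We prove that every quasi-isometrically embedded hyperbolic plane in $\Sol$ is quasivertical, with a bound depending only on the quasi-isometry constants. In particular, no such plane lies in the upper half-space. This solves a problem and confirms a conjecture of Farb and Mosher from 2000. The proof combines coarse separation, a volume estimate for horizontal slices, and quadrilaterals of vertical geodesics. We also treat the unimodular analogues of $\Sol$ in higher dimensions, where every quasi-isometrically embedded hypersurface of pinched negative curvature turns out to be close to a coordinate hyperplane.
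\end{abstract}

\maketitle

\section{Introduction}

The geometry $\Sol$ is $\R^3$ with the metric $e^{-2t}dx^2+e^{2t}dy^2+dt^2$. The coordinate $t$ is the \textit{height}, and the lines $\{(x,y)\}\times\R$ are the \textit{vertical geodesics}. Following Farb and Mosher \cite{FMProblems}, a subset $\Sigma$ is \textit{$R$-quasivertical} if each of its points is within distance $R$ of a vertical geodesic which is entirely contained in the $R$-neighborhood of $\Sigma$. The planes $\{x=x_0\}$ and $\{y=y_0\}$ are isometrically embedded copies of $\h^2$, and are unions of vertical geodesics.

In the model space of a solvable Baumslag--Solitar group, every quasi-isometrically embedded hyperbolic plane is close to an isometrically embedded one. This is a main step in the rigidity theorem of \cite{FMBS}, and it fails in $\Sol$. One can glue the half-planes $\{x\geq 0,\ y=0\}$ and $\{x=0,\ y\geq 0\}$ along their common boundary, or arrange four half-planes in a pinwheel around a horizontal square. Both examples appear in \cite[Section 5]{FMProblems}, and both are quasivertical. Farb and Mosher posed the problem of showing that all quasi-isometrically embedded hyperbolic planes in $\Sol$ are quasivertical, uniformly in the quasi-isometry constants \cite[Problem 20]{FMProblems}. They observed that a failure would lead, in the limit, to such a plane inside the half-space $\{t\geq 0\}$, and they conjectured that there is none \cite[Conjecture 21]{FMProblems}.

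In this paper we prove both statements. The argument works for a larger family of groups. Let $a,b\geq 1$, and let $A$ and $B$ be real $a\times a$ and $b\times b$ matrices whose eigenvalues have positive real part, with $\tr A=\tr B$. Let $G(A,B)$ be $\R^a\times\R^b\times\R$ with the product and left-invariant metric
$$(x,y,t)(x',y',t')=(x+e^{tA}x',\,y+e^{-tB}y',\,t+t'),\qquad ds^2=|e^{-tA}dx|^2+|e^{tB}dy|^2+dt^2.$$
Taking $A=B=(1)$ gives $\Sol$. The fundamental group of the mapping torus of any Anosov automorphism of a torus is quasi-isometric to some $G(A,B)$. Vertical geodesics and quasivertical sets are defined as before. A map $\phi$ is a \textit{$K$-quasi-isometric embedding}, for $K\geq 1$, if
$$d(p,p')/K-K\leq d(\phi(p),\phi(p'))\leq Kd(p,p')+K.$$

\begin{theorem}\label{thm:main}
Let $G=G(A,B)$, and let $M$ be a complete, simply connected Riemannian manifold of dimension $\dim G-1$ with sectional curvature in $[-\kappa,-1]$. Let $\phi:M\to G$ be a $K$-quasi-isometric embedding. There is a constant $R$, depending only on $G$, $\kappa$ and $K$, so that the following hold.
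\begin{enumerate}
\item The image $\phi(M)$ is $R$-quasivertical.
\item If $a=1$ and $b\geq 2$, then $\phi(M)$ is within Hausdorff distance $R$ of a hyperplane $\{x=x_0\}$. If $a\geq 2$ and $b=1$, the same is true with a hyperplane $\{y=y_0\}$.
\item One of $a$ and $b$ equals $1$. That is, no such $\phi$ exists when $a,b\geq 2$.
\end{enumerate}
\end{theorem}

\begin{corollary}
For every $K$ there is an $R$ so that the image of every $K$-quasi-isometric embedding $\h^2\to\Sol$ is $R$-quasivertical. In particular, the image is not contained in $\{t\geq 0\}$.
\end{corollary}

The hyperplanes in Part 2 are isometrically embedded, and they are bilipschitz to homogeneous manifolds of negative curvature \cite{Heintze}. So when $\dim G\geq 4$, Theorem \ref{thm:main} lists all possible images up to bounded distance. The codimension assumption cannot be dropped: for $A=I_2$ and $B=(2)$, the hyperplane $\{y=0\}$ is a copy of $\h^3$, and it contains totally geodesic planes lying in $\{t\leq 0\}$. We do not address the non-unimodular case $\tr A\neq\tr B$, and we do not determine which unions of vertical geodesics occur in $\Sol$.

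Farb and Mosher proposed their problem as a route to the quasi-isometric rigidity of $\Sol$. Rigidity was later established by a different route, the coarse differentiation of Eskin--Fisher--Whyte \cite{EFW1}, \cite{EFW2}; see \cite{Peng} and the recent preprint \cite{OpenAI} for more general solvable groups. These rigidity theorems concern coarsely surjective maps and do not describe embedded hyperbolic planes. We know of no earlier solution to the problem or the conjecture. We borrow two objects from \cite{EFW1}, namely boxes and quadrilaterals, but we use neither coarse differentiation nor the rigidity theorems.

\vspace{.3cm}

\noindent\textbf{Proof outline.} The image $\Sigma=\phi(M)$ has two sides, and both come near every point of $\Sigma$. The main task is to show that neither side has a bottom: from any point far enough from $\Sigma$, one can go down a prescribed amount and find a point on the same side at controlled distance. Since $M$ is non-amenable and $G$ is amenable and unimodular, $\Sigma$ meets only an exponentially small proportion of the vertical segments in the middle of a large box. So the partition into two sides is nearly invariant under the vertical flow. This flow contracts the $x$-direction while it expands the $y$-direction, so near the bottom of a box the side locally depends on $y$ alone, up to a small error. If the side changed at two different values of $y$, then $\Sigma$ would coarsely contain a large quadrilateral, which hyperbolicity forbids. Hence a side which occupies a set of $y$-values at one scale also occupies a nearby set at the next larger scale. The errors are summable, so this can be repeated forever, and larger scales in $y$ correspond to lower heights.

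When $b\geq 2$, a single point does not separate $\R^b$, so the side cannot change in the $y$-direction at all. This gives Parts 2 and 3.

\vspace{.3cm}

\noindent\textbf{Organization of the paper.} Section \ref{sec:prelim} fixes notation and constructs the two sides of $\Sigma$. Section \ref{sec:vertical} proves Part 1 of Theorem \ref{thm:main}, and Section \ref{sec:higher} proves Parts 2 and 3.

\section{Sol-type groups and hyperbolic hypersurfaces}\label{sec:prelim}

Fix $G$, $M$ and $\phi$ as in Theorem \ref{thm:main}. A \textit{constant} is a number depending only on $G$, $\kappa$, $K$ and any parameters named in the statement at hand. We may therefore compose $\phi$ with a left translation of $G$ whenever convenient. We write $\Nb_r(E)$ for the closed $r$-neighborhood of $E$, $|E|$ for Lebesgue measure, and $o=(0,0,0)\in G$.

\subsection{The geometry of $G(A,B)$}

Changing the Euclidean norms on $\R^a$ and $\R^b$ changes the metric of $G$ by a bilipschitz factor. Using $\int_0^\infty|e^{-uA}v|^2du$ as the square of a new norm, and likewise for $B$, we may assume that there are $0<\lambda\leq\Lambda$ with
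$$e^{\lambda u}|v|\leq|e^{uA}v|\leq e^{\Lambda u}|v|\quad\text{and}\quad e^{\lambda u}|w|\leq|e^{uB}w|\leq e^{\Lambda u}|w|\qquad (u\geq 0).$$
Set $\theta=1-e^{-\lambda}$. The horizontal unit balls at height $t$ are the ellipsoids
$$X_t=\{x\in\R^a : |e^{-tA}x|\leq 1\},\qquad Y_t=\{y\in\R^b : |e^{tB}y|\leq 1\}.$$
For $u\geq 0$ they satisfy
\begin{equation}\label{eq:balls}
X_{t-u}\subset e^{-\lambda u}X_t,\qquad X_{t+u}\subset e^{\Lambda u}X_t,\qquad Y_{t+u}\subset e^{-\lambda u}Y_t,\qquad Y_{t-u}\subset e^{\Lambda u}Y_t.
\end{equation}
Since $\tr A=\tr B$, the Riemannian volume of $G$ is $dx\,dy\,dt$. The \textit{flip} $(x,y,t)\mapsto(y,x,-t)$ is an isometry $G(A,B)\to G(B,A)$. So each statement below has a counterpart in which $x$ and $y$ are exchanged and heights are reversed.

\begin{lemma}\label{lem:basic}
The following hold in $G$.
\begin{enumerate}
\item Along a path of length at most $\ell$ with heights in $[t_-,t_+]$, the coordinate $x$ changes by an element of $\ell X_{t_+}$ and the coordinate $y$ changes by an element of $\ell Y_{t_-}$.
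\item For $u\geq 0$, the sets $(x+X_{t+u})\times\{y\}\times\{t\}$ and $\{x\}\times(y+Y_{t-u})\times\{t\}$ have diameter at most $2u+2$.
\item If a set has diameter at most $r$, then its convex hull in the coordinates $(x,y,t)$ has diameter bounded in terms of $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
At height $t$, a unit tangent vector has $\dot x\in X_t$ and $\dot y\in Y_t$, which gives (1). For (2), move vertically by $u$, cross a unit ball, and move back. For (3), left translations are affine in these coordinates, so we may assume that the set lies in the compact ball $\Nb_r(o)$.
\end{proof}

\subsection{Hyperbolic hypersurfaces}

Note that $\dim M=a+b\geq 2$. We will use three standard properties of $M$.
\begin{enumerate}
\item[(M1)] The volume of a ball of radius $r>0$ is bounded above and below by positive constants depending on $r$.
\item[(M2)] For compact $E\subset M$ and $u\geq 0$, we have $\vol\Nb_u(E)\geq e^u\vol E$. Indeed, pushing points a distance $u$ radially away from a fixed point is injective, and has Jacobian at least $e^u$ by comparison with curvature $-1$.
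\item[(M3)] There is a constant $\delta$ so that for any path of length at most $\ell$, where $\ell\geq 2$, the geodesic with the same endpoints lies in the $(\delta\log_2\ell+1)$-neighborhood of the path \cite[Proposition III.H.1.6]{BH}.
\end{enumerate}

Take a smooth, locally finite partition of unity $(\chi_i)$ on $M$, with $\chi_i$ supported in the unit ball about a point $p_i$. By Lemma \ref{lem:basic}(3), the map $\sum\chi_i\,\phi(p_i)$, formed in coordinates, is within a constant distance of $\phi$. After increasing $K$, we may therefore assume that $\phi$ is smooth. It is then a proper map, and
$$\Sigma=\phi(M)$$
is closed. For each $\rho\geq 0$ there is a constant $C$ so that every compact $E\subset M$ satisfies
\begin{equation}\label{eq:volumes}
\vol\Nb_\rho(\phi(E))\leq C\vol\Nb_1(E)\qquad\text{and}\qquad \vol E\leq C\vol\Nb_1(\phi(E)).
\end{equation}
For the first inequality, use (M1) to compare both sides with the size of a maximal $2$-separated subset of $E$. For the second, do the same with a maximal $K(K+2)$-separated subset, whose image is $2$-separated.

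\subsection{The two sides of $\Sigma$}

The next lemma is a uniform version of the coarse separation theorem of Farb--Schwartz \cite{FS}; see also Kapovich--Kleiner \cite{KK}. We include a proof of the form we need.

\begin{lemma}\label{lem:sides}
There is a locally constant function $\sigma:G\setminus\Sigma\to\{\pm1\}$ with the following property. For every $D\geq 0$ there is a constant $R(D)$ so that each point of $\Sigma$ is within distance $R(D)$ of points $z_+$ and $z_-$ with $\sigma(z_\pm)=\pm1$ and $d(z_\pm,\Sigma)>D$.
\end{lemma}

\begin{proof}
Since $\phi$ is proper and $G$ is simply connected, the mod $2$ intersection number of $\phi$ with a path joining $z,z'\in G\setminus\Sigma$ depends only on $z$ and $z'$. It is additive under concatenation. So there is a locally constant $\sigma$ for which $\sigma(z)\neq\sigma(z')$ exactly when this number is odd.

Take a smooth, locally finite partition of unity $(\chi_i)$ on $G$, with $\chi_i$ supported in the unit ball about a point $z_i$. Choose $p_i\in M$ with $d(z_i,\phi(p_i))=d(z_i,\Sigma)$. Let $\psi(z)\in M$ be the Riemannian center of mass of the points $p_i$ with weights $\chi_i(z)$. The map $\psi:G\to M$ is smooth, and $\psi(z)$ lies in any closed ball containing the $p_i$ of positive weight \cite{Karcher}. These $p_i$ satisfy $d(z,\phi(p_i))\leq d(z,\Sigma)+2$, so their mutual distances are at most $K(2d(z,\Sigma)+4+K)$. Hence there is a constant $C$ with
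\begin{equation}\label{eq:cone}
d(z,\phi(\psi(z)))\leq C\,(d(z,\Sigma)+1)\qquad\text{for all } z\in G.
\end{equation}
In particular $\psi\circ\phi$ is at bounded distance from the identity of $M$. It is thus properly homotopic to the identity, and has degree one.

Let $p$ be a regular value of both $\psi$ and $\psi\circ\phi$. Then $\psi^{-1}(p)$ is a properly embedded $1$-manifold, it is transverse to $\phi$, and its intersection number with $\phi$ is odd. Circles have even intersection number, so some component is a line with odd intersection number. Remove from this line the arc between its first and last points on $\Sigma$. What remains is two unbounded rays on which $\sigma$ takes opposite values. By \eqref{eq:cone}, each ray starts within distance $C$ of $\phi(p)$. So each contains a point at distance exactly $C(D+2)$ from $\phi(p)$, and by \eqref{eq:cone} again this point is at distance at least $D+1$ from $\Sigma$. By Sard's theorem such points $p$ are dense, so we may take $R(D)=C(D+2)+1$.
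\end{proof}

We extend $\sigma$ to a Borel function on $G$ by setting $\sigma=0$ on $\Sigma$. Any connected set on which $\sigma$ is not identically $1$ or identically $-1$ meets $\Sigma$.

\section{Vertical geodesics}\label{sec:vertical}

In this section we prove Part 1 of Theorem \ref{thm:main}. Most of the work goes into the following proposition. The point of the statement is that $D_0$ does not depend on $h$.

\begin{proposition}\label{prop:descent}
There is a constant $D_0$, and for each integer $h\geq 0$ a constant $R_h$, with the following property. If $d(z,\Sigma)>D_0$, then there is a point $z'$ with
$$\sigma(z')=\sigma(z),\qquad t(z')=t(z)-h,\qquad d(z,z')\leq R_h.$$
\end{proposition}

We first deduce Part 1 from the proposition.

\begin{proof}[Proof of Part 1 of Theorem \ref{thm:main}]
Let $z\in\Sigma$, and take $z_\pm$ from Lemma \ref{lem:sides} with $D=D_0$. Apply Proposition \ref{prop:descent} to both points with $h=\lceil R(D_0)\rceil+1$. We obtain two points of opposite signs, within a constant distance of $z$, whose heights are at most $t(z)-1$. The straight segment between them meets $\Sigma$. By Lemma \ref{lem:basic}(3), there is then a constant $S$ so that every $z\in\Sigma$ is within distance $S$ of a point of $\Sigma$ of height at most $t(z)-1$. By the flip, after increasing $S$, it is also within distance $S$ of a point of $\Sigma$ of height at least $t(z)+1$.

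Iterating gives points $z_i=(x_i,y_i,t_i)\in\Sigma$, for $i\in\Z$, with $z_0=z$, $d(z_i,z_{i+1})\leq S$ and $t_{i+1}\geq t_i+1$. Put $C=Se^{\Lambda S}$. By Lemma \ref{lem:basic}(1) and \eqref{eq:balls},
$$x_{i+1}-x_i\in CX_{t_i}\qquad\text{and}\qquad y_{i+1}-y_i\in CY_{t_i}.$$
Summing geometric series, the limits $x_*=\lim_{i\to-\infty}x_i$ and $y_*=\lim_{i\to+\infty}y_i$ exist and satisfy $x_i-x_*\in(C/\theta)X_{t_i}$ and $y_i-y_*\in(C/\theta)Y_{t_i}$. Thus $d(z_i,(x_*,y_*,t_i))\leq 2C/\theta$ for every $i$. Every real number is within $S$ of some $t_i$, so the vertical geodesic over $(x_*,y_*)$ lies in the $(S+2C/\theta)$-neighborhood of $\Sigma$. It passes within $2C/\theta$ of $z$, as required.
\end{proof}

The proof of Proposition \ref{prop:descent} has four steps, one in each subsection below.
\begin{enumerate}
\item Most vertical segments in the middle of a large box miss $\Sigma$.
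\item No large quadrilateral of vertical segments lies near $\Sigma$.
\item Consequently, $\sigma$ coarsely changes sign at no more than one place on a typical slice in the $y$-direction.
\item On a typical slice, a sign which is present at one scale is therefore present at all larger scales.
\end{enumerate}

\subsection{$\Sigma$ is sparse in boxes}

A \textit{box with bottom $r$ and top $s$}, for $r\leq s$, is a set $Q=(x+X_s)\times(y+Y_r)\subset\R^a\times\R^b$. At a height $t$ far from both ends of $[r,s]$, the slice $Q\times\{t\}$ is wide in every direction. The next lemma is the only place where we use $\tr A=\tr B$.

\begin{lemma}\label{lem:sparse}
There is a constant $c>0$, and for each $\rho\geq 0$ a constant $C_\rho$, so that for every box $Q$ with bottom $r$ and top $s$, and every $t\in[r,s]$,
$$\big|\{w\in Q : d((w,t),\Sigma)\leq\rho\}\big|\leq C_\rho\, e^{-c\min(s-t,\,t-r)}\,|Q|.$$
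\end{lemma}

\begin{proof}
Translate so that $t=0$ and $Q=X_s\times Y_r$. Let $W\subset Q$ be the set in question, and put
$$m=\min(s,-r),\qquad \ell=\frac{\lambda m}{\Lambda+1},\qquad u=\frac{\ell-\rho-1}{K}-2.$$
If $u<0$, then $m$ is bounded in terms of $\rho$ and there is nothing to prove. So assume $u\geq 0$.

A path of length at most $\ell$ starting at height $0$ changes $x$ and $y$ by vectors of norm at most $\ell e^{\Lambda\ell}\leq e^{\lambda m}$. By \eqref{eq:balls}, such vectors lie in $X_s$ and $Y_r$ respectively. Hence $\Nb_\ell(Q\times\{0\})\subset 2Q\times[-\ell,\ell]$, and so
$$\vol\Nb_\ell(Q\times\{0\})\leq 2^{a+b+1}\ell\,|Q|.$$

Let $E=\phi^{-1}(\Nb_\rho(Q\times\{0\}))$, a compact set. Then $W\times[0,1]\subset\Nb_{\rho+1}(\phi(E))$, and by the choice of $u$ we have $\Nb_1(\phi(\Nb_{u+1}(E)))\subset\Nb_\ell(Q\times\{0\})$. Now \eqref{eq:volumes} and (M2) give
$$|W|\leq C\vol\Nb_1(E)\leq Ce^{-u}\vol\Nb_{u+1}(E)\leq C^2\,2^{a+b+1}\,\ell e^{-u}\,|Q|,$$
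where $C$ depends on $\rho$. The lemma follows with $c=\lambda/(2K(\Lambda+1))$.
\end{proof}

\begin{lemma}\label{lem:segments}
There is a constant $C_*$ with the following property. Let $Q$ be a box with bottom $r$ and top $s$, let $L\geq 0$, and suppose $r+L\leq s-L$. Then
$$\big|\{w\in Q : \{w\}\times[r+L,s-L]\text{ meets }\Sigma\}\big|\leq C_*e^{-cL}|Q|.$$
\end{lemma}

\begin{proof}
If the segment meets $\Sigma$, then $d((w,t),\Sigma)\leq 1$ for one of the heights $t=r+L,\,r+L+1,\ldots$ in $[r+L,s-L]$. By Lemma \ref{lem:sparse}, the height $t$ accounts for measure at most $C_1(e^{-c(s-t)}+e^{-c(t-r)})|Q|$. Now sum over $t$.
\end{proof}

\subsection{Quadrilaterals}

Two vertical geodesics with the same $y$-coordinate approach each other going up, and two with the same $x$-coordinate approach each other going down. So four vertical segments can nearly close up into a loop. These loops are the quadrilaterals of \cite{EFW1}.

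\begin{lemma}\label{lem:quad}
For every $N\geq 1$ there is a constant $k_0$ so that the following holds for $k\geq k_0$. If $|e^{-kA}(x_1-x_2)|=1$ and $1\leq|y_1-y_2|\leq N$, then the four segments
$$S_{ij}=\{(x_i,y_j)\}\times[0,k],\qquad i,j\in\{1,2\},$$
are not all contained in $\Nb_{10\sqrt{k}}(\Sigma)$.
\end{lemma}

\begin{proof}
Join the tops of $S_{1j}$ and $S_{2j}$, and the bottoms of $S_{i1}$ and $S_{i2}$, by horizontal segments of length at most $N$. This gives a loop passing through $S_{11},S_{21},S_{22},S_{12}$ in that order. Divide it into four arcs, each consisting of one $S_{ij}$ and the horizontal segment after it.

Take $k$ large enough that $\eta=(k/4)e^{-\lambda k/4}<1$, and consider a path of length at most $k/4$. If it starts at height at most $k/2$, it stays at heights at most $3k/4$, so it changes $x$ by an element of $\eta X_k$. Otherwise it stays at heights at least $k/4$, so it changes $y$ by an element of $\eta Y_0$. In neither case can it join $S_{11}$ to $S_{22}$, or $S_{21}$ to $S_{12}$. So opposite arcs of the loop are at distance at least $k/4-2N$.

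Suppose that all four segments lie in $\Nb_{10\sqrt{k}}(\Sigma)$. Mark $O(k)$ points along the loop at spacing at most $1$, including the endpoints of the four arcs. For each marked point choose a point of $M$ whose image is within $10\sqrt{k}+N$ of it, and join consecutive choices by geodesics. The result is a loop $\alpha_1\alpha_2\alpha_3\alpha_4$ in $M$ of length $O(k^{3/2})$, and each $\phi(\alpha_i)$ lies within $O(\sqrt{k})$ of the corresponding arc in $G$. For large $k$, both $d(\alpha_1,\alpha_3)$ and $d(\alpha_2,\alpha_4)$ are therefore at least $k/(8K)$.

Let $\gamma$ be the geodesic joining the endpoints of $\alpha_1\alpha_2$. By (M3), there is $\ell=O(\log k)$ so that every point of $\gamma$ is within $\ell$ of $\alpha_1\cup\alpha_2$ and also within $\ell$ of $\alpha_3\cup\alpha_4$. Since $\gamma$ is connected, some point of $\gamma$ is within $\ell$ of both $\alpha_1$ and $\alpha_2$. This point is within $\ell$ of $\alpha_3$ or $\alpha_4$ as well. So $k/(8K)\leq 2\ell$, which is false for large $k$.
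\end{proof}

\subsection{$\sigma$ changes sign at most once}

We will average $\sigma$ in the $y$-direction, using weights for which an average at one scale is exactly an average of averages at smaller scales. Let $U_0,U_1,\ldots$ be independent random vectors, uniformly distributed in $\theta Y_0$. For $r\in\Z$, let $\nu_r$ be the law of $\sum_{l\geq 0}e^{-(r+l)B}U_l$. The first summand is uniformly distributed in $\theta Y_r$, and \eqref{eq:balls} gives
\begin{equation}\label{eq:nested}
\theta Y_r+Y_{r+1}\subset Y_r.
\end{equation}
So $\nu_r$, and the law of each nonempty initial partial sum, is supported in $Y_r$ and has density at most $\theta^{-b}/|Y_r|$.

\begin{definition}
The \textit{average side at scale $r$} is
$$\sigma_r(x,y,t)=\int\sigma(x,y+\eta,t)\,d\nu_r(\eta).$$
\end{definition}

The following properties are immediate from the construction.
\begin{enumerate}
\item[(A1)] The function $\sigma_r(x,\cdot,t)$ is continuous, since it is the convolution of a bounded function with an integrable one.
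\item[(A2)] For $q\geq 1$, the number $\sigma_r(x,y,t)$ is the mean of $\sigma_{r+q}(x,\cdot,t)$ with respect to a probability measure on $y+Y_r$ of density at most $\theta^{-b}/|Y_r|$. For $q=1$ this measure is uniform on $y+\theta Y_r$.
\item[(A3)] If $|\sigma_r(x,y,t)|<1$, then $\{x\}\times(y+Y_r)\times\{t\}$ meets $\Sigma$.
\end{enumerate}

\begin{lemma}\label{lem:wall}
For every $N\geq 1$ there are constants $\rho\geq 1$, $H$ and $\epsilon>0$ with the following property. Let $x\in\R^a$, $r\in\Z$ and $T\geq r+H$, and suppose that
\begin{equation}\label{eq:clean}
\big|\{y\in(N+1)Y_r : d((x,y,T),\Sigma)\leq\rho\}\big|\leq\epsilon|Y_r|.
\end{equation}
Then $\{y\in NY_r : |\sigma_r(x,y,T)|\leq 0.9\}$ is contained in a translate of $3Y_r$.
\end{lemma}

The idea is that each place where the sign changes produces long vertical segments near $\Sigma$, for most nearby values of $x$. Two such places would produce a quadrilateral.

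\begin{proof}
Translate so that $x=0$ and $r=0$. Let $k$ be a large integer, to be chosen in terms of $N$, and put
$$L=\sqrt{k},\qquad H=k+L,\qquad \rho=2L+2,\qquad \epsilon=\frac{\theta^b|Y_k|}{100\,|Y_0|}.$$
Suppose that $y^1,y^2\in NY_0$ satisfy $|\sigma_0(0,y^j,T)|\leq 0.9$ and $|y^1-y^2|>3$. We will reach a contradiction.

Set $y^j_0=y^j$. By (A1), (A2) and the intermediate value theorem, we can inductively choose $y^j_{l+1}\in y^j_l+\theta Y_l$ with $\sigma_{l+1}(0,y^j_{l+1},T)=\sigma_l(0,y^j_l,T)$. Thus
\begin{equation}\label{eq:mixed}
|\sigma_l(0,y^j_l,T)|\leq 0.9\qquad(j=1,2,\quad 0\leq l\leq k).
\end{equation}
By \eqref{eq:nested}, the sets $J^j_l=y^j_l+Y_l$ decrease with $l$. So they all lie in $(N+1)Y_0$ and contain the point $y_j:=y^j_k$, and we have $1\leq|y_1-y_2|\leq 2N+2$. Let $\nu^j_l$ be the translate of $\nu_l$ by $y^j_l$.

Let $I=X_{T+L}$, and let $F$ be the set measured in \eqref{eq:clean}. By the choice of $\epsilon$ we have $\nu^j_l(F)\leq 0.01$. If $y\in(N+1)Y_0\setminus F$, then $I\times\{y\}\times\{T\}$ misses $\Sigma$ by Lemma \ref{lem:basic}(2), so
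\begin{equation}\label{eq:across}
\sigma(x,y,T)=\sigma(0,y,T)\qquad\text{for all }x\in I.
\end{equation}

Call $x\in I$ \textit{good} if, for $j=1,2$ and all $0\leq l\leq k$,
$$\nu^j_l\big(\{y : \{(x,y)\}\times[l+L,T]\text{ meets }\Sigma\}\big)\leq 0.01.$$
The box $I\times J^j_l$ has bottom $l$ and top $T+L$. By Lemma \ref{lem:segments} and Markov's inequality, the proportion of $I$ which is not good is at most
$$200\,(k+1)\,\theta^{-b}\,C_*\,e^{-c\sqrt{k}}.$$
For large $k$ this is less than $2^{-a-1}$.

Let $x$ be good. Together with \eqref{eq:across}, this gives $\sigma(x,y,l+L)=\sigma(0,y,T)$ for all $y$ outside a set of $\nu^j_l$-measure at most $0.02$. Then \eqref{eq:mixed} implies $|\sigma_l(x,y^j_l,l+L)|\leq 0.94$, so $\{x\}\times J^j_l\times\{l+L\}$ meets $\Sigma$ by (A3). This set contains $(x,y_j,l+L)$ and has diameter at most $2L+2$. Letting $l$ vary, we find that
$$\{(x,y_j)\}\times[0,k]\subset\Nb_{3L+3}(\Sigma)\subset\Nb_{10\sqrt{k}}(\Sigma)\qquad(j=1,2).$$

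It remains to find two good points at the right distance. Choose $v\in\R^a$ with $|e^{-kA}v|=1$. Since $T+L\geq k+2L$, we have $v\in e^{-2\lambda L}I\subset\frac12 I$ for large $k$. So $x$ and $x+v$ both lie in $I$ whenever $x\in\frac12 I$. The set of $x\in\frac12 I$ for which one of them is not good has measure less than $2^{-a}|I|=|\frac12 I|$. Hence there are good points $x_1$ and $x_2=x_1+v$. For large $k$, the four segments $\{(x_i,y_j)\}\times[0,k]$ contradict Lemma \ref{lem:quad}, applied with $2N+2$ in place of $N$.
\end{proof}

\subsection{Passing to larger scales}

We now fix some constants. Choose an integer $q\geq 1$ with $\theta^{-b}|3Y_q|<\frac12|Y_0|$, and put
$$N_0=2/\theta,\qquad N=(N_0+2)e^{\Lambda(q+1)}.$$
By \eqref{eq:balls},
\begin{equation}\label{eq:window}
(N_0+2)Y_r\subset(N_0+2)Y_{r-1}\subset NY_{r+q}\qquad\text{for all }r.
\end{equation}
Let $\rho$, $H$ and $\epsilon$ be given by Lemma \ref{lem:wall} for this $N$. Decreasing $\epsilon$, we may assume $\epsilon\leq\theta^b/10$.

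Let $s\geq H+q$ be an integer, to be fixed in a moment. For integers $r\leq -s$ put $T_r=(r+s)/2$. Thus $T_{-s}=0$, and $T_r\geq r+q+H$ for all such $r$.

\begin{definition}
A point $x\in X_s$ is \textit{typical} if, for every integer $r\leq -s$,
\begin{equation}\label{eq:typical}
\big|\{y\in(N+1)Y_{r+q} : d((x,y,T_r),\Sigma)\leq\rho\}\big|\leq\epsilon|Y_{r+q}|.
\end{equation}
\end{definition}

Choose a constant $p\geq 0$ with $(N+1)Y_{r+q}\subset Y_{r-p}$ for all $r$. Apply Lemma \ref{lem:sparse} to the box $X_s\times Y_{r-p}$ at height $T_r$. By Markov's inequality, the proportion of $X_s$ on which \eqref{eq:typical} fails for a given $r$ is at most
$$\frac{C_\rho\,|Y_{-p}|}{\epsilon\,|Y_q|}\,e^{-c(s-r)/2}.$$
The sum over $r\leq -s$ is $O(e^{-cs})$. We fix the constant $s$ so large that \textit{more than half of $X_s$ is typical}, and we put
$$D_0=4s+4.$$

\begin{lemma}\label{lem:typical}
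Let $x$ be typical and let $r\leq -s$. There is a translate $E_r$ of $3Y_{r+q}$ so that
\begin{enumerate}
\item $|\sigma_{r+q}(x,\cdot,T_r)|>0.9$ on $NY_{r+q}\setminus E_r$, and
\item if $y\in(N_0+1)Y_r$ and $\pm\sigma_r(x,y,T_r)\geq\frac12$, then there is a point $y'\in(y+Y_r)\setminus E_r$ with $\pm\sigma_{r+q}(x,y',T_r)>0.9$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is Lemma \ref{lem:wall} at scale $r+q$. For (2), the measure in (A2) gives $E_r$ mass less than $\frac12$, by the choice of $q$. So $\pm\sigma_{r+q}(x,\cdot,T_r)$ is positive at some $y'\in(y+Y_r)\setminus E_r$. By \eqref{eq:window}, Part (1) applies at $y'$.
\end{proof}

\begin{lemma}\label{lem:persist}
Suppose that $d(o,\Sigma)>D_0$, and let $x$ be typical. Then for every integer $r\leq -s$ there is a point $y_r\in N_0Y_r$ with
$$\sigma(o)\,\sigma_r(x,y_r,T_r)\geq\tfrac12.$$
\end{lemma}

\begin{proof}
We may assume $\sigma(o)=1$, and we induct downward on $r$. By Lemma \ref{lem:basic}(2), the connected set $X_s\times Y_{-s}\times\{0\}$ lies within distance $D_0$ of $o$, so $\sigma=1$ on it. Hence we can take $y_{-s}=0$.

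Given $y_r$, take $y'\in(y_r+Y_r)\setminus E_r$ from Lemma \ref{lem:typical}(2). Since $E_r$ is compact and convex, there is a linear functional $f$ with $f(y')>\max_{E_r}f$. Let $J=y_{r-1}+Y_{r-1}$ be the translate of $Y_{r-1}$ on which $f$ attains its minimum at $y'$. Then $J$ contains $y'$ and is disjoint from $E_r$. Moreover
$$y_{r-1}\in(N_0+1)Y_r+Y_{r-1}\subset\big((1-\theta)(N_0+1)+1\big)Y_{r-1}\subset N_0Y_{r-1},$$
so $J\subset NY_{r+q}$ by \eqref{eq:window}. Since $J$ is connected, (A1) and Lemma \ref{lem:typical}(1) show that $\sigma_{r+q}(x,\cdot,T_r)>0.9$ on all of $J$. By (A2),
$$\sigma_{r-1}(x,y_{r-1},T_r)\geq 0.9.$$

Finally we lower the height from $T_r$ to $T_{r-1}=T_r-\frac12$. This can change $\sigma(x,y,\cdot)$ only if $d((x,y,T_r),\Sigma)\leq 1\leq\rho$. By \eqref{eq:typical}, the set of such $y\in J$ has Lebesgue measure at most $\epsilon|Y_{r-1}|$. So the average changes by at most $2\theta^{-b}\epsilon\leq 0.2$, and $\sigma_{r-1}(x,y_{r-1},T_{r-1})\geq 0.7$.
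\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:descent}]
Translate so that $z=o$, and choose a typical $x$. Apply Lemma \ref{lem:persist} with $r=-s-2h$, so that $T_r=-h$. There is then some $y\in y_r+Y_r$ with $\sigma(x,y,-h)=\sigma(o)$. The point $z'=(x,y,-h)$ lies in the compact set $X_s\times(N_0+1)Y_{-s-2h}\times\{-h\}$, so its distance from $o$ is bounded by a constant depending on $h$.
\end{proof}

\section{Higher dimensions}\label{sec:higher}

In this section we prove Parts 2 and 3 of Theorem \ref{thm:main}. Call a point $z\in G$ \textit{deep} if $d(z,\Sigma)>D_0$. We first show that when $b\geq 2$, the side of a deep point does not depend on its $y$-coordinate.

\begin{lemma}\label{lem:factor}
Suppose $b\geq 2$. If two deep points differ only in their $y$-coordinates, then $\sigma$ takes the same value at both.
\end{lemma}

\begin{proof}
Translate so that the points are $o$ and $z=(0,\bar y,0)$. Left translation by $z$ adds $\bar y$ to the $y$-coordinate and does not change $x$ or $t$. More than half of $X_s$ is typical for $\Sigma$, and more than half is typical for $z^{-1}\Sigma$, so some $x$ is typical for both. Choose $r\leq -s$ with $\bar y\in Y_r$. Applying Lemma \ref{lem:persist} to $\Sigma$ and to $z^{-1}\Sigma$ gives points $y,\tilde y\in(N_0+1)Y_r$ with
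$$\sigma(o)\,\sigma_r(x,y,T_r)\geq\tfrac12\qquad\text{and}\qquad\sigma(z)\,\sigma_r(x,\tilde y,T_r)\geq\tfrac12.$$
By Lemma \ref{lem:typical} and \eqref{eq:window}, the continuous function $\sigma_{r+q}(x,\cdot,T_r)$ has no zero on $NY_{r+q}\setminus E_r$, and on this set it takes a value of sign $\sigma(o)$ and a value of sign $\sigma(z)$. After a linear change of coordinates, this set is the difference of two round balls in $\R^b$. It is connected because $b\geq 2$, so $\sigma(o)=\sigma(z)$.
\end{proof}

\begin{lemma}\label{lem:saturated}
Suppose $b\geq 2$. There is a constant $R'$ so that for all $\ell\geq 0$,
$$(x,y,t)\in\Nb_\ell(\Sigma)\quad\Longrightarrow\quad\{x\}\times\R^b\times\{t\}\subset\Nb_{\ell+R'}(\Sigma).$$
\end{lemma}

\begin{proof}
Translations of the $y$-coordinate are isometries, so it is enough to treat $\ell=0$. Translate the given point of $\Sigma$ to $o$, and let $y\in\R^b$. We must bound $d((0,y,0),\Sigma)$.

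Choose a constant $m\geq 0$ with $C_{D_0}e^{-cm}<1$. Lemma \ref{lem:sides} gives points $z_\pm=(x_\pm,y_\pm,t_\pm)$ of sign $\pm1$, within a constant distance of $o$, with $d(z_\pm,\Sigma)>D_0+2m+2$. Fix one of the two signs. By Lemma \ref{lem:sparse}, there is a deep point $(x',y',t_\pm)$ with
$$x'\in x_\pm+X_{t_\pm+m},\qquad y'\in y+y_\pm+Y_{t_\pm-m}.$$
The point $(x',y_\pm,t_\pm)$ is within $2m+2$ of $z_\pm$, so it is deep and has sign $\pm1$. By Lemma \ref{lem:factor}, $(x',y',t_\pm)$ has sign $\pm1$ as well. This last point is within $4m+4$ of $(0,y,0)z_\pm$, and hence within a constant distance of $(0,y,0)$. So a ball of constant radius about $(0,y,0)$ contains points of both signs, and it must meet $\Sigma$.
\end{proof}

\begin{proof}[Proof of Parts 2 and 3 of Theorem \ref{thm:main}]
Suppose first that $a,b\geq 2$, and let $(x,y,t)\in\Sigma$. Applying Lemma \ref{lem:saturated} and then its flipped version, we find that all of $\R^a\times\R^b\times\{t\}$ lies in a bounded neighborhood of $\Sigma$. This contradicts Lemma \ref{lem:sparse} and proves Part 3.

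For Part 2, by the flip we may assume $a=1$ and $b\geq 2$. Let $R$ be the constant from Part 1. By Part 1 and Lemma \ref{lem:saturated}, every point of $\Sigma$ is within distance $R$ of a hyperplane $\{x=x_0\}$ which is contained in $\Nb_{R+R'}(\Sigma)$. It remains to show that there is only one such hyperplane.

Suppose that $\{x=x_1\}$ and $\{x=x_2\}$ are two of them. For any $k$, we can translate $\Sigma$ by an element $(0,0,t)$ so that $|e^{-kA}(x_1-x_2)|=1$. Choose $y_1,y_2$ with $|y_1-y_2|=1$. Then the four segments $\{(x_i,y_j)\}\times[0,k]$ lie in $\Nb_{R+R'}(\Sigma)$, which contradicts Lemma \ref{lem:quad} once $k$ is large. So $\Sigma$ is within Hausdorff distance $R+R'$ of a single hyperplane.
\end{proof}

\begin{thebibliography}{EFW13}

\bibitem[BH99]{BH}
M.~R. Bridson and A.~Haefliger, \textit{Metric spaces of non-positive curvature}, Grundlehren Math. Wiss. 319, Springer, 1999.

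\bibitem[EFW12]{EFW1}
A.~Eskin, D.~Fisher and K.~Whyte, \textit{Coarse differentiation of quasi-isometries I: Spaces not quasi-isometric to Cayley graphs}, Ann. of Math. (2) 176 (2012), 221--260.

\bibitem[EFW13]{EFW2}
A.~Eskin, D.~Fisher and K.~Whyte, \textit{Coarse differentiation of quasi-isometries II: Rigidity for Sol and lamplighter groups}, Ann. of Math. (2) 177 (2013), 869--910.

\bibitem[FM98]{FMBS}
B.~Farb and L.~Mosher, \textit{A rigidity theorem for the solvable Baumslag--Solitar groups}, with an appendix by D.~Cooper, Invent. Math. 131 (1998), 419--451.

\bibitem[FM00]{FMProblems}
B.~Farb and L.~Mosher, \textit{Problems on the geometry of finitely generated solvable groups}, in Crystallographic groups and their generalizations (Kortrijk, 1999), Contemp. Math. 262, Amer. Math. Soc., 2000, 121--134. Numbering as in arXiv:math/0005184.

\bibitem[FS96]{FS}
B.~Farb and R.~Schwartz, \textit{The large-scale geometry of Hilbert modular groups}, J. Differential Geom. 44 (1996), 435--478.

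\bibitem[Hei74]{Heintze}
E.~Heintze, \textit{On homogeneous manifolds of negative curvature}, Math. Ann. 211 (1974), 23--34.

\bibitem[Kar77]{Karcher}
H.~Karcher, \textit{Riemannian center of mass and mollifier smoothing}, Comm. Pure Appl. Math. 30 (1977), 509--541.

\bibitem[KK05]{KK}
M.~Kapovich and B.~Kleiner, \textit{Coarse Alexander duality and duality groups}, J. Differential Geom. 69 (2005), 279--352.

\bibitem[Ope26]{OpenAI}
OpenAI, \textit{Quasi-isometric recognition of virtually polycyclic groups}, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem[Pen11]{Peng}
I.~Peng, \textit{Coarse differentiation and quasi-isometries of a class of solvable Lie groups I, II}, Geom. Topol. 15 (2011), 1883--1925 and 1927--1981.

\end{thebibliography}

\end{document}
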